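\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypotheses}[theorem]{Hypotheses}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\N{\mathbb N}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\bW{\mathbf W}
\def\bR{\mathbf R}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\allowdisplaybreaks

\title{Finite Lyapunov Exponents for Evolution Equations Driven by Brownian Rough Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the linear equation $dy=Ay\,dt+\sum_{k=1}^mG_ky\,dx^k$, where $A$ is a parabolic operator with compact resolvent, $x$ is a Brownian rough path and the operators $G_k$ may be of first order. We prove that all its Lyapunov exponents are finite, with no assumption of non-degeneracy, translation invariance or smallness on the noise. In particular, for every diffusivity and every white-in-time flow made of finitely many smooth vector fields, a passive scalar almost surely decays no faster than exponentially. We then give a necessary and sufficient condition for the decay rate to be bounded uniformly in the initial datum.
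\end{abstract}

\maketitle

\section{Introduction}
The pathwise theory of evolution equations with rough noise, developed by Gubinelli and Tindel \cite{GT}, now covers large classes of parabolic problems (see, e.g., \cite{GHN}). Addona, Lorenzi and Tessitore \cite{ALT} proved that the solution of a linear equation of this kind gains space regularity at positive times. On a bounded domain, such a gain makes the solution operator compact. The multiplicative ergodic theorem \cite{Ru,BGS} then describes the long-time behaviour by Lyapunov exponents $\gamma_1\ge\gamma_2\ge\cdots$, which belong to $[-\infty,\infty)$. Smoothing estimates bound these numbers only from above. They leave open whether the noise can reinforce the dissipation so much that $\gamma_1=-\infty$, in which case every solution decays faster than any exponential.

We settle this question for the problem
\begin{equation}\label{eq}
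\left\{\begin{array}{ll}
dy(t)=Ay(t)dt+\sum_{k=1}^mG_ky(t)dx^k(t),& t>0,\\[1mm]
y(0)=\psi,
\end{array}\right.
\end{equation}
in a Hilbert space $E$, when $x$ is the Stratonovich Brownian rough path. The operator $A$ need not be self-adjoint. The operators $G_k$ may be bounded, as in \cite{ALT}, or have half the order of $A$, as for transport noise.

Let $\gamma(\psi)$ be the exponential rate of the solution, and let $P$ be a spectral projection of $A$ of finite rank. Our main result, Theorem \ref{main}, gives a deterministic constant $C_P$ such that $\gamma(\psi)\ge-C_P$ almost surely, provided that some Lipschitz path $x$ steers $\psi$ out of $\ker P$. No condition on the noise is needed when $P\psi\ne0$. For parabolic systems on the torus, it follows that $\gamma(\psi)$ is finite for every $\psi\neq0$ and that every $\gamma_n$ is finite. We also characterize the equations for which $\gamma(\psi)$ is bounded from below uniformly in $\psi$ (Corollary \ref{cor}).

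The model case is the advection--diffusion equation
\begin{equation}\label{scalar}
dy=\kappa\Delta y\,dt+\sum_{k=1}^mb_k\cdot\nabla y\circ dW^k\qquad\text{on }\mathbb T^d,
\end{equation}
with divergence-free fields $b_k$. Here the finiteness of $\gamma(\psi)$ means that $\|\nabla y\|^2/\|y\|^2$ has a finite time average, so that the scalar keeps a positive length scale, the Batchelor scale (see \cite{MD}). We obtain this for every $\kappa>0$ and all smooth $b_k$. Randomness cannot be dispensed with: super-exponential decay occurs for abstract time-periodic parabolic equations \cite{EZK} and for advection--diffusion by suitable deterministic flows \cite{Ro}.

In \cite{HR}, Hairer and Rosati point out that the bound $\gamma(\psi)>-\infty$ is unknown in general. They prove it, uniformly in $\psi$, for systems with a translation invariant and non-degenerate noise of order zero, by constructing a Lyapunov functional for $y/|y|$. They allow infinitely many noise modes and, under further assumptions, obtain a spectral gap.

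In \cite{HPRY}, the top exponent of a scalar advected by the two-dimensional Navier--Stokes flow with non-degenerate random forcing is bounded from below by a negative power of $\kappa$. For a four-mode instance of \eqref{scalar}, a bound uniform in $\kappa$ is proved in \cite{CC}. See also \cite{St} for recent work on white-in-time flows. We are not aware of an earlier result for arbitrary coefficients. On the other hand, our constants are not explicit, and we prove nothing about the limit $\kappa\to0$. Fractional drivers and infinite-dimensional noise are not covered either.

The proof starts from the subharmonicity method of Herman \cite{He}. Applied to the intensity of the noise, this method gives lower bounds for almost every intensity (compare \cite{DDGK}), but gives none at a prescribed one. The new ingredient is a comparison principle (Proposition \ref{comparison}). It says that, at a cost linear in time, Gaussian increments can be replaced by any suitably bounded increments with the same mean and covariance, which may even depend on the past. We choose these increments among paths that are either nearly constant or have a good intensity larger than one, and we discard all paths on which the solution becomes too small. Continuity of the solution with respect to the rough path reduces each step to finitely many variables.

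Several devices in the proof are borrowed. The convexity of means of subharmonic functions is used as in \cite{SS,DK}, and the replacement of one block at a time is Lindeberg's. Factoring out an invariant subspace is familiar from \cite{FK}. Moment matching by convex separation is classical, and it is combined with hypercontractivity in \cite{HOL}.

Section \ref{s2} contains the assumptions, two estimates for complex drivers and a decomposition of the Brownian rough path. Section \ref{s3} proves the comparison principle and does not refer to the equation. The main results are in Section \ref{s4}, and Section \ref{s5} applies them to parabolic systems.

\medskip
\paragraph{\bf Notation} We fix $1/3<\eta<\eta_1<1/2$. The space $\mathcal H_T$ consists of the paths $h\in W^{1,2}([0,T];\R^m)$ with $h(0)=0$, and $\|h\|=\|\dot h\|_{L^2}$. We identify these paths with their canonical lifts. Their closure in the $\eta$-H\"older rough path metric $\varrho_\eta$ is $\mathcal D^\eta_T$, and $\|X\|_\eta=[x]_{\eta}+\|\mathbb X\|_{2\eta}^{1/2}$ for $X=(x,\mathbb X)\in\mathcal D^\eta_T$. We write $X+h$ for the translation of $X$ by $h\in\mathcal H_T$, and $zX$ for its dilation by $z\in\R$. Both operations are jointly continuous. The Stratonovich lift $\bW$ of an $m$-dimensional Brownian motion $W$ is the almost sure limit of the dyadic piecewise linear approximations of $W$ (see \cite{FH,FV}). The constant $-\infty$ counts as a (pluri)subharmonic function. Finally, $\delta=10^{-3}$ and $b=9000$.

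\section{Preliminary results and the rough evolution operator}\label{s2}
Let $V\subset E\subset V'$ be a Gelfand triple of separable complex Hilbert spaces. The norm of $E$ is denoted by $|\cdot|$.

\begin{hypotheses}\label{h1}
The embedding $V\subset E$ is compact, and there are $c_0,c_1>0$ such that, for every $u\in V$,
\begin{enumerate}[\rm (i)]
\item $A\in\mathscr L(V,V')$ satisfies $\re\langle Au,u\rangle\le-c_0|u|_V^2+c_1|u|^2$;
\item $G_k\in\mathscr L(V,E)$ satisfies $|\re\langle G_ku,u\rangle|\le c_1|u|^2$, for $k=1,\dots,m$.
\end{enumerate}
\end{hypotheses}

Then $A$ generates an analytic semigroup $(S(t))_{t\ge0}$, which is compact for $t>0$. If $x\in\mathcal H_T$, or if $x$ is a complex path of the same class, then \eqref{eq} has a unique variational solution. We denote its evolution operator by $S^x(t,s)$ and set $S^x(t)=S^x(t,0)$.

By (ii), $G_k^*=2M_k-G_k$ on $V$ for some $M_k\in\mathscr L(E)$. Hence $G_k$ extends to $\mathscr L(E,V')$ and $\langle G_k^2u,u\rangle=-|G_ku|^2+2\langle G_ku,M_ku\rangle$. Since $|z|^2-\re z^2=2(\im z)^2$, there are $c_2,\delta_0>0$ such that
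\begin{equation}\label{coer}
\re\Big\langle\Big(2A+z^2\sum_kG_k^2\Big)u,u\Big\rangle+|z|^2\sum_k|G_ku|^2\le-c_0|u|_V^2+c_2|u|^2
\end{equation}
for every $z$ in the rectangle $Q=\{|\re z|<4,\ |\im z|<\delta_0\}$. By \cite{KR}, for $z\in Q$, $u\in E$ and Lipschitz $h\in\mathcal H_T$, the It\^o equation
\begin{equation}\label{ito}
dy=\Big(A+\frac{z^2}2\sum_kG_k^2+\sum_k\dot h^kG_k\Big)y\,dt+z\sum_kG_ky\,dW^k,\qquad y(0)=u,
\end{equation}
has a unique variational solution. Our second set of assumptions says that \eqref{eq} is well posed in the rough sense. It is verified for parabolic systems in Section \ref{s5}.

\begin{hypotheses}\label{h2}
The following properties hold for every $T>0$.
\begin{enumerate}[\rm (i)]
\item The map $x\mapsto S^x(T)$ extends to a continuous map $X\mapsto S^X(T)$ from $\mathcal D^\eta_T$ to $\mathscr L(E)$.
\item There is $C_T$ such that, for $x\in\mathcal H_T$ with $\|x\|_\eta\le1$, $s\in[0,T]$ and $u\in E$,
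\[
\sup_{t\in[s,T]}|S^x(t,s)u|^2+\int_s^T|S^x(t,s)u|_V^2dt\le C_T|u|^2.
\]
\item For $z\in[0,3]$ and $h=0$, the solution to \eqref{ito} satisfies $y(T)=S^{z\bW}(T)u$ almost surely.
\end{enumerate}
\end{hypotheses}

Hypotheses \ref{h1} and \ref{h2} are in force until the end of Section \ref{s4}. By continuity, the concatenation of rough paths corresponds to the composition of their solution operators.

\subsection{Complex translations and complex intensities}

\begin{lemma}\label{entire}
For every $T>0$ there is $\Theta>0$ with the following property. If $\|X\|_\eta\le1/2$ and $\Lambda:\R^D\to\mathcal H_T$ is linear with norm at most one, then $\xi\mapsto S^{X+\Lambda\xi}(T)$ extends to an entire function $F:\C^D\to\mathscr L(E)$, and
\begin{equation}\label{growth}
\log\|F(\zeta)\|\le\Theta(1+|\zeta|^2),\qquad\zeta\in\C^D.
\end{equation}
\end{lemma}

\begin{proof}
Let first $x\in\mathcal H_T$ satisfy $\|x\|_\eta\le1$, and put $h=\Lambda\zeta$. The function $y=S^{x+h}(\cdot)u$ solves
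\[
y(t)=S^x(t,s)y(s)+\sum_k\int_s^tS^x(t,r)G_ky(r)\dot h^k(r)dr.
\]
By Hypothesis \ref{h2}(ii) and Minkowski's inequality, the integral operator has norm at most $C\|\dot h\|_{L^2(s,s')}$ on $C([s,s'];E)\cap L^2(s,s';V)$. We can split $[0,T]$ into at most $1+4C^2|\zeta|^2$ intervals on which this norm is at most $1/2$. The Neumann series on these intervals give both the holomorphy and \eqref{growth}.

In general, we approximate $X$ by such paths $x$. The corresponding entire functions satisfy \eqref{growth} and converge on $\R^D$ by Hypothesis \ref{h2}(i). Vitali's theorem gives their convergence on $\C^D$.
\end{proof}

The next lemma is the classical subharmonicity argument. It produces a good intensity $z$, which we cannot prescribe.

\begin{lemma}\label{intensity}
For every $P\in\mathscr L(E)$ of finite rank there is $C_0\ge1$ with the following property. Let $\ell,\alpha\ge1$ and $|u|=1$. Assume that $|PS^h(\ell)u|\ge e^{-\alpha\ell}$ for some Lipschitz path $h$ with $\|h\|\le1$. Then there is a deterministic $z\in[2,3]$ such that, with probability at least $1-\delta$,
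\begin{equation}\label{good}
|PS^{z\bW}(\ell)u|\ge e^{-C_0\alpha\ell},\qquad|S^{z\bW}(\ell)u|\le e^{C_0\alpha\ell}.
\end{equation}
\end{lemma}

\begin{proof}
The constants below do not depend on $\ell,\alpha,u,h$. Let $y_z$ solve \eqref{ito}. From \eqref{coer}, Hypothesis \ref{h1}(ii) and $\int_0^\ell|\dot h|\le\ell$, we get
\begin{equation}\label{energy}
\E|y_z(\ell)|^2+\E|Py_z(\ell)|^2\le e^{2C\ell},\qquad z\in Q.
\end{equation}
The coefficients of \eqref{ito} are polynomials in $z$, and the a priori estimate for the inhomogeneous equation is uniform on $Q$. A Neumann series therefore shows that $z\mapsto y_z(\ell)$ is holomorphic with values in $L^2(\Omega;E)$. Locally, its Taylor series converges almost surely.

Set $f_z=e^{-C\ell}|Py_z(\ell)|$. For $r>0$, the function $z\mapsto\E\log(f_z^2+r)$ is continuous and subharmonic. Letting $r\downarrow0$, we see that $v(z)=-\E\log f_z$ is superharmonic in $Q$. Moreover, $v\ge0$ by \eqref{energy}, and $v(0)\le(\alpha+C)\ell$.

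Let $\omega>0$ be the harmonic measure of the slit $[2,3]$ in $Q\setminus[2,3]$, seen from $0$. The minimum principle gives $v(0)\ge\omega\inf_{[2,3]}v$. Hence $v(z)\le C'\alpha\ell$ for some $z\in[2,3]$. Since $\E\log^+f_z\le1$, Markov's inequality yields
\[
\P(\log f_z\le-r\alpha\ell)\le(C'+1)/r,\qquad r>0.
\]
By Girsanov's theorem and Hypothesis \ref{h2}(iii), $y_z(\ell)=S^{z\bW+h}(\ell)u$. The Cameron--Martin formula and the Cauchy--Schwarz inequality give
\[
\P(z\bW\in B)\le e^{1/8}\,\P(z\bW+h\in B)^{1/2}
\]
for every Borel set $B$. So the first inequality in \eqref{good} fails with probability at most $\delta/2$ if $C_0$ is large. The same holds for the second one, by \eqref{energy} with $h=0$.
\end{proof}

\subsection{A decomposition of the Brownian rough path}
We now write $\bW$ as a rough path which is always small, plus a finite-dimensional path which is exactly Gaussian. To achieve both properties, we reveal the small scales of $W$ continuously and stop when they become too large.

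Fix $T\in\N$, and let $(h_{n,i})$, $n\ge0$, be the scalar Schauder functions on $[0,T]$. Their derivatives form an orthonormal basis of $L^2(0,T)$, and each derivative is supported between two consecutive integers. Those of level at most $n$ span the piecewise linear paths with mesh $2^{-n}$. For real $\sigma\ge0$, set $s_n(\sigma)=\min\{1,(n-\sigma)^+\}$ and $D(\sigma)=mT2^{\lceil\sigma\rceil}$. Define $\Lambda_\sigma:\R^{D(\sigma)}\to\mathcal H_T$ by
\[
\Lambda_\sigma\xi=\sum_{n\le\lceil\sigma\rceil}\sum_i\sqrt{1-s_n(\sigma)}\,\xi_{n,i}h_{n,i},\qquad\xi_{n,i}\in\R^m.
\]
This map has norm at most one. Take independent $\R^m$-valued Brownian motions $B_{n,i}$, and put
\[
W=\sum_{n,i}B_{n,i}(1)h_{n,i},\qquad Y_\sigma=\sum_{n,i}\big(B_{n,i}(1)-B_{n,i}(s_n(\sigma))\big)h_{n,i}.
\]
Let $\bR_\sigma=(R_\sigma,\mathbb R_\sigma)=\bW-Y_\sigma$. The $\sigma$-fields $\mathcal G_\sigma$ generated by the variables $B_{n,i}(s)$, $s\le s_n(\sigma)$, decrease with $\sigma$. The rough path $\bR_\sigma$ is the limit of the piecewise linear approximations of $R_\sigma$, so it is $\mathcal G_\sigma$-measurable. The path $Y_\sigma$ is independent of $\mathcal G_\sigma$ and has the law of $\Lambda_\sigma\xi$, with $\xi$ standard Gaussian. By Bessel's inequality, every component $Z$ of $Y_\sigma$, or of a partial sum of the series defining $R_\sigma$, satisfies
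\begin{equation}\label{bessel}
\E\Big|\int_0^Tf\,dZ\Big|^2\le\int_0^Tf^2dt,\qquad f\in L^2(0,T).
\end{equation}

\begin{proposition}\label{decomp}
Let $\varepsilon>0$ and $n_0\in\N$. Then $\bW=\bR+\Lambda_\tau\xi$, where $\tau\ge n_0$, $\bR$ and $\xi$ are random and satisfy the following properties:
\begin{enumerate}[\rm (i)]
\item $\|\bR\|_{\eta_1}\le\varepsilon$, and $D(\tau)$ has finite moments of all orders;
\item given $(\tau,\bR)$, the vector $\xi$ is standard Gaussian in $\R^{D(\tau)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $n\in\N$, the path $R_n$ consists of independent Brownian bridges of length $2^{-n}$. For $k\ne l$, we apply \eqref{bessel} conditionally on the $k$th component and use Fatou's lemma. This gives
\[
\E|R_n(t)-R_n(s)|^2\le C\big(|t-s|\wedge2^{-n}\big),\qquad
\E|\mathbb R_n^{kl}(s,t)|^2\le C|t-s|\big(|t-s|\wedge2^{-n}\big).
\]
The diagonal entries of $\mathbb R_n$ are half the squares of the increments. All moments are equivalent in the first two Wiener chaoses. Hence the Kolmogorov criterion \cite[Theorem 3.1]{FH} gives $c>0$ such that $\E\|\bR_n\|_{\eta_1}^p\le C_p2^{-cpn}$ for every $p\geq1$.

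The increments of $R_\sigma$ and the off-diagonal entries of $\mathbb R_\sigma$ are the conditional expectations, given $\mathcal G_\sigma$, of the same quantities for $\bW$. So their H\"older norms are backward submartingales. By Doob's inequality,
\begin{equation}\label{doob}
\E\sup_{\sigma\ge n}\|\bR_\sigma\|_{\eta_1}^p\le C_p'2^{-cpn},\qquad p>2.
\end{equation}
Let $\tau$ be the supremum of $n_0$ and of all $\sigma$ such that $\|\bR_\sigma\|_{\eta_1}\ge\varepsilon$, and set $\bR=\bR_\tau$. The map $\sigma\mapsto\bR_\sigma$ is continuous, so (i) follows from \eqref{doob}. When $\sigma$ runs backwards, $\tau$ is a stopping time for $(\mathcal G_\sigma)$. The strong Markov property of the $B_{n,i}$ then gives (ii).
\end{proof}

Suppose now that $T=2\ell$ with $\ell\in\N$. For $i=1,2$, let $\bW^{[i]}$, $Y_\sigma^{[i]}$ and $\bR_\sigma^{[i]}$ have the increments of $\bW$, $Y_\sigma$ and $\bR_\sigma$ on the $i$th half of $[0,T]$, and be constant on the other half. If we split $\xi=(\xi^1,\xi^2)$ accordingly, then $Y^{[1]}_\sigma$ and $Y^{[2]}_\sigma$ have the laws of $\Lambda_\sigma(\xi^1,0)$ and $\Lambda_\sigma(0,\xi^2)$.

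\begin{lemma}\label{stable}
For every $\rho>0$ there are $\varepsilon>0$ and $n_0\in\N$ with the following property. If $\bR\in\mathcal D_T^{\eta_1}$ is deterministic and $\|\bR\|_{\eta_1}\le\varepsilon$, then $\|\bR\|_\eta\le1/2$, $\|S^{\bR}(T)-S(T)\|\le\rho$, and
\[
\P\Big(\big\|S^{\bR+zY_\sigma^{[i]}}(T)-S^{z\bW^{[i]}}(T)\big\|>\rho\Big)\le\delta,\qquad\sigma\ge n_0,\quad z\in[2,3],\quad i=1,2.
\]
\end{lemma}

\begin{proof}
Only the last inequality needs a proof. Put $Y=zY_\sigma^{[i]}$ and let $\bR=(R,\mathbb R)$ satisfy $\|\bR\|_{\eta_1}\le1$. The second levels of $\bR+Y$ and $Y$ differ by
\[
\mathbb R(s,t)+\int_s^t(R(r)-R(s))\otimes dY(r)+\int_s^tdY(r)\otimes(R(t)-R(r)).
\]
By \eqref{bessel}, this difference has $L^p$ norm at most $C_p\|\bR\|_{\eta_1}|t-s|^{2\eta_1}$. The same inequality bounds the $L^p$ norms of the two levels of $Y$ by $C_p|t-s|^{1/2}$ and $C_p|t-s|$. The Kolmogorov criterion for distances \cite[Theorem 3.3]{FH} gives
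\[
\E\varrho_\eta(\bR+Y,Y)\le C\|\bR\|_{\eta_1},
\]
uniformly in $\sigma$ and $z$. We can also apply this estimate conditionally to $z\bR_\sigma^{[i]}$, which is independent of $Y$ and tends to zero in probability as $\sigma\to\infty$. Since $z\bW^{[i]}=z\bR_\sigma^{[i]}+Y$, we conclude that $\bR+z'Y_\sigma^{[i]}\to z\bW^{[i]}$ in probability as $\|\bR\|_{\eta_1}\to0$, $\sigma\to\infty$ and $z'\to z$. The assertion follows from Hypothesis \ref{h2}(i) and the compactness of $[2,3]$.
\end{proof}

\section{A comparison principle for plurisubharmonic functions}\label{s3}
In this section $\xi,\xi',\xi''$ are independent standard Gaussian vectors in $\R^D$, and $\mathfrak n$ is their law. Unless stated otherwise, constants are absolute.

\begin{definition}
A compact set $\Gamma\subset\{\zeta\in\R^D:|\zeta|^2\le bD\}$ is \emph{balanced} if it carries a finitely supported probability measure with mean zero and covariance matrix $I$.
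\end{definition}

\begin{lemma}\label{balanced}
Write $\xi=(\xi^1,\xi^2)$, according to a splitting of the coordinates. Let $\Gamma\subset\{\zeta\in\R^D:|\zeta|^2\le bD\}$ be compact and contain $0$. If there are $z_1,z_2\ge2$ such that
\[
\P\big((z_1\xi^1,0)\in\Gamma\big)\ge1-3\delta,\qquad\P\big((0,z_2\xi^2)\in\Gamma\big)\ge1-3\delta,
\]
then $\Gamma$ is balanced.
\end{lemma}

\begin{proof}
Suppose that it is not. By Carath\'eodory's theorem, $0$ is outside the convex hull of $\{(\zeta,\zeta\otimes\zeta-I):\zeta\in\Gamma\}$, which is compact. By separation, there is a polynomial $q$ of degree at most two such that $\E q(\xi)=0$ and $q<0$ on $\Gamma$.

Let $t_1,t_2$ be the traces of the two diagonal blocks of the quadratic part of $q$. Then $t_1+t_2=-q(0)>0$. We may assume that $t_1\ge t_2$. The variable $U=q(z_1\xi^1,0)$ then has mean $z_1^2t_1-t_1-t_2>0$, and it is not constant.

By hypercontractivity, $U_0=U-\E U$ satisfies $\|U_0\|_4\le3\|U_0\|_2$. H\"older's inequality gives $\|U_0\|_1\ge\|U_0\|_2/9$. On the other hand,
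\[
\|U_0\|_1=2\E U_0^+\le2\|U_0\|_2\,\P(U_0>0)^{1/2}.
\]
Hence $\P(U>0)\ge1/324>3\delta$, which contradicts the assumption.
\end{proof}

The next lemma shows that a heavy-tailed complex perturbation of $\xi$ dominates every balanced set. The perturbation must not depend on the set, and its size must be polynomial in $D$.

\begin{lemma}\label{domination}
There is $c_*\ge b$ with the following property. Let $\mathsf t$ be independent of $\xi,\xi',\xi''$, with $\P(\mathsf t>t)=(c_*D^2/t)^{3/2}$ for $t\ge c_*D^2$, and set
\begin{equation}\label{Z}
Z=\xi+\sqrt{\mathsf t}\,(\xi'+i\xi'').
\end{equation}
Let $\phi$ be subharmonic in $\C^D=\R^{2D}$ and bounded from above by a multiple of $1+|\zeta|^2$. Then every balanced set contains a point $\zeta$ such that $\phi(\zeta)\le\E\phi(Z)$.
\end{lemma}

\begin{proof}
Let $\nu$ be a measure as in the definition of a balanced set. It suffices to prove that $\int\phi\,d\nu\le\E\phi(Z)$, and we may assume that $\phi\not\equiv-\infty$. Let $p_t$ be the centred Gaussian density on $\R^{2D}$ with covariance $tI$, and put $\beta=1+1/D$.

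\emph{Step 1.} We prove that
\begin{equation}\label{kernel}
|\nu*p_t-\mathfrak n*p_t|\le C_1(D^2/t)^{3/2}p_{\beta t},\qquad t\ge bD^2.
\end{equation}
For $w,a\in\R^{2D}$, set $r=|w|/\sqrt t$ and $\theta=|a|/\sqrt t$. For $s\in[0,1]$, direct differentiation gives
\[
\Big|\frac{d^3}{ds^3}p_t(w-sa)\Big|\le C\theta^3(1+r+\theta)^3e^{\theta r}p_t(w)
\le CD^{3/2}\theta^3e^{3D\theta^2}e^{r^2/(4D)}p_t(w).
\]
Here we used $\theta r\le r^2/(8D)+2D\theta^2$ and $(1+r+\theta)^3\le CD^{3/2}e^{r^2/(8D)+\theta^2}$. Moreover, $e^{r^2/(4D)}p_t(w)\le e\,p_{\beta t}(w)$. For $t\ge bD^2$, the integral of $|a|^3e^{3D|a|^2/t}$ with respect to either $\nu$ or $\mathfrak n$ is at most $CD^{3/2}$. Since these measures have the same moments up to order two, Taylor's formula yields \eqref{kernel}.

Jensen's inequality also gives $\mathfrak n*p_t\ge e^{-D/(2t)}p_t$. In particular,
\begin{equation}\label{lowerk}
p_t\le2\,\mathfrak n*p_t,\qquad t\ge D.
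\end{equation}

\emph{Step 2.} The function $t\mapsto\int\phi\,p_t$ is finite and nondecreasing, and $\int\phi^+p_t=O(t)$ as $t\to\infty$. Hence $\int|\phi|p_t=O(t)$. In particular, $\phi$ is a tempered distribution and $\lambda=\frac12\Delta\phi$ is a nonnegative tempered measure. Set
\[
M(t)=\int\phi\,(\mathfrak n*p_t),\qquad N(t)=\int\phi\,(\nu*p_t).
\]
Then $M'(t)=\int\mathfrak n*p_t\,d\lambda\ge0$ and $N'(t)=\int\nu*p_t\,d\lambda$. By \eqref{kernel}, $M(t)-N(t)=O(t^{-1/2})$ as $t\to\infty$. By \eqref{kernel} and \eqref{lowerk},
\[
|M'(t)-N'(t)|\le2C_1(D^2/t)^{3/2}M'(\beta t),\qquad t\ge bD^2.
\]
Choose $c_*\ge b$ with $c_*^{3/2}\ge3C_1$, and let $t_0=c_*D^2$. Using the mean value inequality, and then changing the variable $\beta t$ into $t$, we obtain
\begin{align*}
\int\phi\,d\nu&\le N(t_0)=M(t_0)+\int_{t_0}^\infty(M'-N')\,dt\\
&\le M(t_0)+\int_{t_0}^\infty\Big(\frac{t_0}t\Big)^{3/2}M'(t)dt=\E M(\mathsf t)=\E\phi(Z).\qedhere
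\end{align*}
\end{proof}

It remains to return from the complex variable $Z$ to the real variable $\xi$. This costs a multiplicative constant. We pay it once for all the variables together, which keeps the estimate linear in their number.

\begin{proposition}\label{comparison}
Let $\phi$ be plurisubharmonic in $\C^{D_1}\times\dots\times\C^{D_N}$, with
\[
\phi(\zeta_1,\dots,\zeta_N)\le\sum_{j=1}^N\Theta_j(1+|\zeta_j|^2),\qquad\Theta_j\ge0.
\]
Let $\Gamma_1\subset\R^{D_1}$ be balanced and, recursively, let a balanced set $\Gamma_j=\Gamma_j(\zeta_1,\dots,\zeta_{j-1})\subset\R^{D_j}$ be given for each choice of $\zeta_1\in\Gamma_1,\dots,\zeta_{j-1}\in\Gamma_{j-1}$. Assume that $\phi(\zeta_1,\dots,\zeta_N)\ge-L$ whenever $\zeta_j\in\Gamma_j$ for every $j$. Then, for independent standard Gaussian vectors $\xi_j$,
\[
\E\phi(\xi_1,\dots,\xi_N)\ge-5L-C_2\sum_{j=1}^N\Theta_jD_j^{7/2},
\]
where $C_2$ is an absolute constant.
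\end{proposition}

\begin{proof}
\emph{Step 1.} Let $Z_j$ be independent vectors of the form \eqref{Z}, with parameters $\mathsf t_j$ and dimensions $D_j$. Set
\[
\phi_j(\zeta_1,\dots,\zeta_j)=\E\phi(\zeta_1,\dots,\zeta_j,Z_{j+1},\dots,Z_N).
\]
Since $\E|Z_j|^2<\infty$, each $\phi_j$ is plurisubharmonic and has at most quadratic growth. By Lemma \ref{domination}, we can choose successively $\zeta_j\in\Gamma_j$ such that $\phi_j(\zeta_1,\dots,\zeta_j)\le\phi_{j-1}(\zeta_1,\dots,\zeta_{j-1})$. Therefore
\begin{equation}\label{step1}
\E\phi(Z_1,\dots,Z_N)=\phi_0\ge\phi(\zeta_1,\dots,\zeta_N)\ge-L.
\end{equation}

\emph{Step 2.} Let $\xi_j'$ be independent copies of the $\xi_j$. The function
\[
\C^N\ni\vartheta\mapsto\E\phi\big((\xi_j\cos\vartheta_j+\xi_j'\sin\vartheta_j)_{j\le N}\big)
\]
is plurisubharmonic. It does not depend on $\re\vartheta$, because the law of each pair $(\xi_j,\xi_j')$ is rotation invariant. Hence
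\[
\Phi(r)=\E\phi\big((\xi_j\cosh r_j+i\xi_j'\sinh r_j)_{j\le N}\big),\qquad r\in\R^N,
\]
is convex or identically $-\infty$. Choose random $r_j>0$ with $\sinh^2r_j=\mathsf t_j$. Then $\xi_j\cosh r_j+i\xi_j'\sinh r_j$ has the law of $Z_j$, so $\E\Phi(r)\ge-L$ by \eqref{step1}. In particular, $\Phi$ is finite, and convexity gives
\[
\Phi(0)\ge5\Phi(r)-4\Phi(5r/4).
\]
Finally, $\Phi(5r/4)\le\sum_j\Theta_j(1+D_j\cosh(5r_j/2))\le C\sum_j\Theta_jD_j\mathsf t_j^{5/4}$, and $\E\mathsf t_j^{5/4}=6(c_*D_j^2)^{5/4}$. Taking expectations completes the proof.
\end{proof}

\section{Lower bounds on the Lyapunov exponents}\label{s4}
By Lemma \ref{entire} and Proposition \ref{decomp}, $\log^+\|S^{\bW}(1)\|$ is integrable. So the exponent
\[
\gamma(\psi)=\limsup_{\N\ni t\to\infty}\frac1t\log|S^{\bW}(t)\psi|
\]
is almost surely at most $\E\log^+\|S^{\bW}(1)\|$. Kingman's theorem defines deterministic numbers $\gamma_1\ge\gamma_2\ge\cdots$ in $[-\infty,\infty)$ by
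\[
\gamma_1+\dots+\gamma_n=\lim_{\N\ni t\to\infty}\frac1t\log\|{\wedge^n}S^{\bW}(t)\|.
\]

Fix a projection $P\ne0$ of finite rank which commutes with the semigroup. The semigroup is invertible on the range of $P$, so there are $c>0$ and $\mu\ge0$ such that
\begin{equation}\label{mu}
|PS(t)u|\ge ce^{-\mu t}|Pu|,\qquad t\ge0,\quad u\in E.
\end{equation}
The data that $P$ can never detect form the closed subspace
\[
\mathcal N_P=\{u\in E:PS^h(t)u=0\text{ for every $t>0$ and every Lipschitz $h\in\mathcal H_t$}\}.
\]
By \eqref{mu}, $\mathcal N_P\subset\ker P$. By concatenation and density, $\mathcal N_P$ is invariant under every $S^X(t)$. Thus $P$ and the operators $S^X(t)$ are well defined on the Hilbert space $\widehat E=E/\mathcal N_P$, whose norm we denote by $|\cdot|_*$. Lemma \ref{intensity} remains true in $\widehat E$, as we see by applying it to a representative of minimal norm.

We now define the states in which the solution will be kept. With $C_0$ as in Lemma \ref{intensity}, set
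\[
\alpha_1=2C_0(\mu+1)+1,\qquad\alpha_2=2C_0(\mu+2\alpha_1+1).
\]
Choose $K>\mu+\alpha_2$ so that the compact operator $S(1)$ on $\widehat E$ has no eigenvalue of modulus $e^{-K}$. Let $u=u^++u^-$ be the corresponding spectral splitting, where $u^+$ ranges in a finite-dimensional space. For some $K'>K$, some $C>0$ and all $\ell\in\N$,
\begin{equation}\label{split}
|S(\ell)u^+|_*\ge C^{-1}e^{-K\ell}|u^+|_*,\qquad|S(\ell)u^-|_*\le Ce^{-K'\ell}|u^-|_*.
\end{equation}
We use the following closed cones in $\widehat E$:
\[
\mathcal C(\theta)=\{|u^-|_*\le\theta|u^+|_*\},\qquad
\mathcal O(r)=\{|Pu|\ge e^{-r}|u|_*\},\qquad
\mathcal U(r)=\mathcal C(1)\cup\mathcal O(r).
\]

\begin{proposition}\label{block}
There is $\ell_0\in\N$ such that, for every integer $\ell\ge\ell_0$, there are $a,\varepsilon>0$ and $n_0\in\N$ with the following property. Let $T=2\ell$, $\sigma\ge n_0$, $\|\bR\|_{\eta_1}\le\varepsilon$ and $0\ne u\in\mathcal U(2\alpha_1\ell)$. Then $\|\bR\|_\eta\le1/2$, and the set $\Gamma$ of all $\zeta\in\R^{D(\sigma)}$ such that
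\[
|\zeta|^2\le bD(\sigma),\qquad
S^{\bR+\Lambda_\sigma\zeta}(T)u\in\mathcal U(\alpha_1\ell),\qquad
|S^{\bR+\Lambda_\sigma\zeta}(T)u|_*\ge a|u|_*
\]
is balanced.
\end{proposition}

\begin{proof}
We split the proof into four steps. The first two describe an interval of length $\ell$ without noise and with noise. The last two combine them.

\emph{Step 1.} If $\ell$ is large, then $S(\ell)$ maps $\mathcal U(\alpha_2\ell)$ into $\mathcal C(1/2)$, and $|S(\ell)u|_*\ge a_1|u|_*$ on this cone, for some $a_1=a_1(\ell)>0$.

For $u\in\mathcal C(1)$, this follows from \eqref{split}. For $u\in\mathcal O(\alpha_2\ell)$, \eqref{mu} gives $|S(\ell)u|_*\ge c'e^{-(\mu+\alpha_2)\ell}|u|_*$. Since $K>\mu+\alpha_2$, \eqref{split} shows that $|S(\ell)u^-|_*\le\frac13|S(\ell)u|_*$ for large $\ell$, and the claim follows.

\emph{Step 2.} If $\ell$ is large and $u\in\mathcal U(2\alpha_1\ell)$, then there is $z\in[2,3]$ such that the following holds with probability at least $1-\delta$. The vector $v=S^{z\bW}(\ell)u$ belongs to $\mathcal O(\alpha_2\ell)$ and satisfies $|v|_*\ge a_2|u|_*$, where $a_2=a_2(\ell)>0$. If $u\in\mathcal C(1)$, then even $v\in\mathcal O((\alpha_1-1)\ell)$.

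For $u\in\mathcal O(2\alpha_1\ell)$, we apply Lemma \ref{intensity} with $h=0$ and $\alpha=\mu+2\alpha_1+1$, which \eqref{mu} allows when $\ell$ is large.

To treat $\mathcal C(1)$, consider the set $\Sigma=\{|u^+|_*=1,\ |u^-|_*\le1\}$. It is weakly compact and does not contain $0$. By the definition of $\widehat E$, for each $u\in\Sigma$ there are $t$ and a Lipschitz path $h$ such that $PS^h(t)u\ne0$. The function $s\mapsto PS^{sh}(t)u$ is entire by Lemma \ref{entire}, so we may assume that $\|h\|\le1$. Since $P$ has finite rank, $u\mapsto|PS^h(t)u|$ is weakly continuous. By compactness, there are finitely many pairs $(t_i,h_i)$ and $c''>0$ such that
\[
\max_i|PS^{h_i}(t_i)u|\ge c''|u|_*,\qquad u\in\mathcal C(1).
\]
Extend each $h_i$ as a constant after $t_i$. By \eqref{mu}, for large $\ell$ we have
\[
\max_i|PS^{h_i}(\ell)u|\ge e^{-(\mu+1)\ell}|u|_*,\qquad u\in\mathcal C(1).
\]
The claim follows from Lemma \ref{intensity} with $\alpha=\mu+1$. Note that $c''$, which depends on $K$, affects only the size of $\ell$.

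\emph{Step 3.} Choose $\ell_0$ so that Steps 1 and 2 apply for $\ell\ge\ell_0$. Let $u\in\mathcal U(2\alpha_1\ell)\subset\mathcal U(\alpha_2\ell)$ satisfy $|u|_*=1$. We consider three drivers $X$ on $[0,T]$, namely $0$, $z_1\bW^{[1]}$ and $z_2\bW^{[2]}$. Here $z_1$ and $z_2$ are given by Step 2, applied to $u$ and to $S(\ell)u\in\mathcal C(1/2)$, respectively.

For the first driver we use Step 1 twice. For the second we use Step 2 and then Step 1, and for the third we use them in the opposite order. We find $a=a(\ell)>0$ such that $v=S^X(T)u$ satisfies
\begin{equation}\label{margin}
v\in\mathcal C(1/2)\cup\mathcal O((\alpha_1-1)\ell),\qquad|v|_*\ge2a,
\end{equation}
surely in the first case, and with probability at least $1-\delta$ in each of the other two.

\emph{Step 4.} There is $\rho>0$, independent of $u$ and $v$, such that \eqref{margin} and $|v'-v|_*\le\rho$ imply $v'\in\mathcal U(\alpha_1\ell)$ and $|v'|_*\ge a$. Take $\varepsilon$ and $n_0$ from Lemma \ref{stable}. Then $\Gamma$ is compact and contains $0$. Moreover, $\P(9|\xi|^2>bD(\sigma))\le\delta$ for a standard Gaussian vector $\xi$ in $\R^{D(\sigma)}$. So Step 3 and Lemma \ref{stable} show that each of $(z_1\xi^1,0)$ and $(0,z_2\xi^2)$ belongs to $\Gamma$ with probability at least $1-3\delta$. Lemma \ref{balanced} completes the proof.
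\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
Assume Hypotheses $\ref{h1}$ and $\ref{h2}$, and let $P$ be a projection of finite rank which commutes with the semigroup. There is a deterministic constant $C_P<\infty$ such that, for every $\psi\in E\setminus\mathcal N_P$,
\[
\gamma(\psi)\ge-C_P\qquad\text{almost surely.}
\]
In particular, this holds whenever $P\psi\ne0$.
\end{theorem}

\begin{proof}
\emph{Step 1.} We prove that $\E\gamma(\psi)\ge-C_P$ if $P\psi\ne0$. Assume that $|\psi|=1$, and choose $J$ such that $\psi\in\mathcal O(2\alpha_12^J\ell_0)$. Set
\[
\ell_j=2^{(J+1-j)^+}\ell_0,\qquad T_N=2(\ell_1+\dots+\ell_N).
\]
Then $\mathcal U(\alpha_1\ell_j)\subset\mathcal U(2\alpha_1\ell_{j+1})$ for every $j\ge1$.

Let $a_j,\varepsilon_j,n_{0,j}$ be the constants of Proposition \ref{block} for $\ell=\ell_j$. We apply Proposition \ref{decomp} with $\varepsilon_j,n_{0,j}$, independently on each interval $[T_{j-1},T_j]$. The driver on this interval becomes $\bR^j+\Lambda_{\tau_j}\xi_j$. Condition on all the pairs $(\tau_j,\bR^j)$, and put $D_j=D(\tau_j)$. Let $F_j$ and $\Theta_j$ be the corresponding entire functions and constants in Lemma \ref{entire}. The function
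\[
\phi(\zeta_1,\dots,\zeta_N)=\log|F_N(\zeta_N)\cdots F_1(\zeta_1)\psi|
\]
is plurisubharmonic and satisfies the growth condition of Proposition \ref{comparison}. Moreover, $\phi(\xi_1,\dots,\xi_N)=\log|S^{\bW}(T_N)\psi|$.

Let $\Gamma_j(\zeta_1,\dots,\zeta_{j-1})$ be the set given by Proposition \ref{block} for the vector $u=F_{j-1}(\zeta_{j-1})\cdots F_1(\zeta_1)\psi$. By induction, $u$ is a nonzero element of $\mathcal U(2\alpha_1\ell_j)$, so this set is balanced. If $\zeta_j\in\Gamma_j$ for every $j$, then $\phi\ge\log|\psi|_*+\sum_j\log a_j$. We apply Proposition \ref{comparison} and remove the conditioning, to get
\begin{equation}\label{mean}
\E\log|S^{\bW}(T_N)\psi|\ge5\log|\psi|_*+\sum_{j=1}^N\Big(5\log a_j-C_2\Theta_j\E D_j^{7/2}\Big).
\end{equation}
Each term of the sum is finite, by Proposition \ref{decomp}(i). For $j>J$ all the terms have the same value, which does not depend on $\psi$. We call it $-2\ell_0C_P$.

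The variable $T_N^{-1}\log|S^{\bW}(T_N)\psi|$ is at most $T_N^{-1}\sum_{j\le N}\Theta_j(1+|\xi_j|^2)$, which converges almost surely and in $L^1$. Fatou's lemma, applied to their difference, and \eqref{mean} give $\E\gamma(\psi)\ge-C_P$.

\emph{Step 2.} We prove that, if $\psi\notin\mathcal N_P$, then $PS^{\bW}(t)\psi\ne0$ almost surely for every large integer $t$. By \eqref{mu}, for such $t$ there is $h\in\mathcal H_t$ with $PS^h(t)\psi\ne0$. By continuity, we may take $h$ piecewise linear with mesh $2^{-n_0}$. We then choose $\varepsilon$ so that $\|\bR\|_{\eta_1}\le\varepsilon$ implies $\|\bR\|_\eta\le1/2$ and $PS^{\bR+h}(t)\psi\ne0$.

Apply Proposition \ref{decomp} with these parameters. Since $h$ is in the range of $\Lambda_\tau$, the real analytic function $\xi\mapsto PS^{\bR+\Lambda_\tau\xi}(t)\psi$ does not vanish identically. So its zero set has Gaussian measure zero.

\emph{Step 3.} Let $\psi\notin\mathcal N_P$, and let $(\mathcal F_t)$ be the filtration of $W$. The exponent $\gamma(\psi)$ equals the exponent of $S^{\bW}(t)\psi$ for the shifted Brownian motion, which is independent of $\mathcal F_t$. Steps 1 and 2 give
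\[
\E[\gamma(\psi)\,|\,\mathcal F_t]\ge-C_P
\]
for every large integer $t$. Since $\gamma(\psi)$ is bounded from above, it is integrable. We let $t\to\infty$ and use the martingale convergence theorem.
\end{proof}

Let $P_j$ be the Riesz projection onto the part of the spectrum of $A$ in the half-plane $\{\re\lambda\ge-j\}$. It has finite rank.

\begin{corollary}\label{cor}
Assume Hypotheses $\ref{h1}$ and $\ref{h2}$. Suppose that $\dim E=\infty$ and that $\bigcap_j\ker P_j=\{0\}$, as is the case if $A$ is self-adjoint. Then the following properties hold.
\begin{enumerate}[\rm (i)]
\item For every $\psi\ne0$, $\gamma(\psi)>-\infty$ almost surely.
\item For every $n\in\N$, $\gamma_n>-\infty$.
\item There is a constant $C$ such that $\gamma(\psi)\ge-C$ almost surely for each $\psi\ne0$ if, and only if, $\mathcal N_{P_j}=\{0\}$ for some $j$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) This is Theorem \ref{main}, since $P_j\psi\ne0$ for some $j$.

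(ii) Consider on $E^{\otimes n}$ the operators obtained by summing the actions of $A$, respectively $G_k$, on the $n$ factors. They satisfy Hypotheses \ref{h1}, with $V$ replaced by the intersection of the $n$ spaces $E\otimes\dots\otimes V\otimes\dots\otimes E$. By the product rule, the new evolution operator is $S^x(t,s)^{\otimes n}$, so Hypotheses \ref{h2}(i) and (ii) are inherited. Likewise, It\^o's product rule shows that a tensor product of solutions to \eqref{ito} solves the corresponding equation in $E^{\otimes n}$. This gives Hypothesis \ref{h2}(iii) for decomposable tensors, and then for all tensors by linearity and continuity.

Choose $j$ so that the range of $P_j$ contains $n$ independent vectors $\psi_1,\dots,\psi_n$. Theorem \ref{main}, applied to $P_j^{\otimes n}$ and $\psi_1\wedge\dots\wedge\psi_n$, yields $\gamma_1+\dots+\gamma_n>-\infty$.

(iii) The condition is sufficient by Theorem \ref{main}. Conversely, suppose that for every $j$ there is $0\ne\psi_j\in\mathcal N_{P_j}$. The solution $y$ starting from $\psi_j$ stays in $\ker P_j$. Let $\theta_j$ be the infimum of $|u|_V^2$ over the vectors $u\in V\cap\ker P_j$ with $|u|=1$. The compactness of $V\subset E$ and the assumption on the kernels imply that $\theta_j\to\infty$. By \eqref{coer},
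\[
\E|y(t)|^2\le e^{(c_2-c_0\theta_j)t}|\psi_j|^2.
\]
The Borel--Cantelli lemma gives $\gamma(\psi_j)\le(c_2-c_0\theta_j)/2$ almost surely, and this bound tends to $-\infty$.
\end{proof}

\section{An example}\label{s5}
Let $E=L^2(\mathbb T^d;\C^p)$ and $V=H^1(\mathbb T^d;\C^p)$. Consider the operators
\[
Au=\sum_{i,j=1}^dD_i(q_{ij}D_ju)+\sum_{i=1}^df_iD_iu+f_0u,\qquad G_ku=b_k\cdot\nabla u+g_ku.
\]
All the coefficients are smooth. The matrix $(q_{ij})$ is real, symmetric and positive definite, the $b_k$ are real vector fields, and the $f_i$ and $g_k$ take values in $\C^{p\times p}$. Hypotheses \ref{h1} follow from an integration by parts. Since $A$ is a lower order perturbation of a self-adjoint elliptic operator, the generalized eigenfunctions of $A^*$ are complete in $E$ (Keldysh's theorem; see \cite{Ag}). This means that $\bigcap_j\ker P_j=\{0\}$.

We check Hypotheses \ref{h2} by the usual flow transformation. By the method of characteristics, the equation $du=\sum_kG_ku\,dx^k$ has the solution operator
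\[
U^X(t)u=w_t\cdot(u\circ\varphi_t),
\]
where $\varphi_t$ is a diffeomorphism of $\mathbb T^d$ and $w_t$ is an invertible matrix field. These objects are defined for every $X\in\mathcal D_T^\eta$. Together with their inverses and all their space derivatives, they are continuous in $(t,X)$ and bounded on bounded sets of rough paths (see \cite[Chapters 10 and 11]{FV}).

It follows that $A^X(t)=U^X(t)^{-1}AU^X(t)$ is a second order system with a scalar principal part. It satisfies Hypothesis \ref{h1}(i) uniformly on bounded sets of rough paths, and it depends continuously on $X$ in $C([0,T];\mathscr L(V,V'))$. Let $\mathcal V^X(t,s)$ be its variational evolution operator. Then
\[
S^X(t,s)=U^X(t)\mathcal V^X(t,s)U^X(s)^{-1}
\]
is the evolution operator of \eqref{eq} when $X\in\mathcal H_T$, and the energy estimate gives Hypothesis \ref{h2}(ii). The same estimate shows that $X\mapsto\mathcal V^X(T,0)$ is continuous in $\mathscr L(E)$. This operator is compact by parabolic regularity, and $X\mapsto U^X(T)$ is strongly continuous. Hence Hypothesis \ref{h2}(i) holds. Finally, $U^{z\bW}$ is the operator built on the Stratonovich flow. The It\^o--Wentzell formula \cite{Ku} gives Hypothesis \ref{h2}(iii) for smooth data, and therefore for all data.

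So Corollary \ref{cor} applies to every such system. This includes the smooth periodic version of the example in \cite{ALT} with Brownian noise, reaction--diffusion systems with arbitrarily degenerate matrix noise, and the induction equation of the kinematic dynamo.

In particular, consider \eqref{scalar} with any $\kappa>0$ and any smooth divergence-free fields $b_1,\dots,b_m$. Here $d\|y\|^2=-2\kappa\|\nabla y\|^2dt$, and the upper limit defining $\gamma(\psi)$ is almost surely a limit, by Ruelle's theorem \cite{Ru}. Thus, for every nonzero $\psi\in L^2(\mathbb T^d)$ with mean zero,
\[
\lim_{t\to\infty}\frac1t\int_0^t\frac{\|\nabla y(s)\|^2}{\|y(s)\|^2}\,ds=-\frac{\gamma(\psi)}\kappa<\infty\qquad\text{almost surely.}
\]

\end{document}
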